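# Eigenfunctions on random covers in variable negative curvature: unique ergodicity and mixing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Laplacian on a uniformly random cover $M_n$ of degree $n$ of a closed orientable surface $M$ with an arbitrary smooth metric of negative curvature. With high probability, *every* new eigenfunction of frequency $1\le\lambda\le n^\theta$ equidistributes over the unit tangent bundle of $M$, with an error $O(\lambda^{-\kappa})$. Every off-diagonal matrix element obeys the same bound. Thus quantum unique ergodicity holds for random covers, relative to the base and with a power saving, in a polynomial range of frequencies. No symmetry or pinching of the curvature is assumed. The result follows from a deterministic estimate for narrow spectral windows on the universal cover of a closed negatively curved manifold. That estimate holds in every dimension and also applies to all strongly convergent sequences of flat unitary bundles.

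## 1. Introduction

A basic question in quantum chaos is how the mass of a solution of
$$-\Delta\psi=\lambda^2\psi,\qquad \|\psi\|_{L^2}=1,\tag{1.1}$$
is distributed when the frequency $\lambda$ is large. On a closed manifold of negative curvature, the quantum ergodicity theorem [30, 33, 7] says that most eigenfunctions equidistribute in phase space. The *quantum unique ergodicity* (QUE) conjecture of Rudnick and Sarnak [28] asserts that all of them do. It is known for Hecke eigenfunctions on compact arithmetic surfaces [19]. In variable curvature, limit measures have positive entropy [2] and, on surfaces, full support [9].

The question has a second form, in which the manifold varies. One takes covers $M_n\to M$ of growing degree and pushes the mass of an eigenfunction down to $M$. For holomorphic newforms on congruence covers, equidistribution in this *level aspect* was conjectured by Kowalski, Michel and VanderKam [17] and proved in [26, 27]. Outside the arithmetic setting, Le Masson and Sahlsten [18] proved quantum ergodicity on large hyperbolic surfaces. This was extended to other locally symmetric spaces [1, 6], to pseudolocal observables [3] and to off-diagonal matrix elements [14]; see [5] for Schreier graphs. These theorems control an average over many eigenfunctions, so they leave room for exceptional ones.

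Random covers are a natural place to rule out such exceptions, and the model makes sense for any metric on the base. Magee, Puder and van Handel [22] proved that the associated representations of the surface group converge strongly. This gives nearly optimal spectral gaps, with a polynomial rate for hyperbolic surfaces [11] and qualitatively in variable curvature [13]. For individual eigenfunctions, Kim and Tao [16] obtained polynomial sup-norm bounds in the hyperbolic case.

In this paper we prove that there are no exceptional new eigenfunctions on random covers of an arbitrary negatively curved surface, at all large frequencies up to a power of the degree. The observables are pulled back from the base, as in [17]. Eigenfunctions lifted from $M$ are not covered, since for them the statement is the original conjecture of [28].

The main point is a regularity property of the universal cover. A function with spectrum in a narrow window oscillates at frequency $\lambda$, but its derivative along a fixed family of horospheres is bounded *independently of $\lambda$*. Its mass is therefore almost invariant under the geodesic flow and regular along unstable leaves. These two properties single out the Liouville measure. The argument uses no harmonic analysis on the universal cover, which is why the curvature may vary.

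Several tools are classical. The positive commutator is of Morawetz type [25], and convex functions were used in this way to study absolutely continuous spectrum in [31]. Equidistribution of expanding horospheres goes back to Margulis [24], and Schubert [29] applied such equidistribution to evolved Lagrangian states. The reduction of integral operators to the group algebra follows [12, 11].

## 2. Main results

Let $M$ be a closed connected smooth Riemannian manifold of dimension $d\ge2$ with negative sectional curvature. We write $M=\Gamma\backslash X$, where $X$ is the universal cover, and $\Delta=\operatorname{div}\nabla$. The geodesic flow $g_t$ on the unit tangent bundle $SM$ preserves the Liouville probability measure $L$. Scalar products are linear in the first argument, and $\|\cdot\|$ denotes the $L^2$ norm or the operator norm.

Our observables are scalar differential operators $D$ on $M$ of order at most $m$, with smooth coefficients. Let $\sigma_D$ be the principal symbol of degree $m$, restricted to $SM$ and normalized by $\sigma_{-iV}(v)=\langle V,v\rangle$ for vector fields $V$. We set
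$$\langle D\rangle:=\int_{SM}\sigma_D\,dL .$$
For $m=0$, the operator is multiplication by a function and $\langle D\rangle$ is its mean. The symbols $\sigma_D$ span a dense subspace of $C(SM)$, so they determine measures on phase space. Each $D$ also acts on every cover of $M$ and on sections of every flat unitary bundle over $M$.

**Convention 2.1** (Comparison relation). We write $x\lesssim y$ or $x=O(y)$ if $|x|\le Cy$, where $C$ depends only on $M$, on the order of any Sobolev norm involved, and on $D$ when it is present. The same applies to constants denoted by $c,C>0$.

We start with the universal cover. For $\lambda\ge1$, let $\mathcal E_\lambda\subset L^2(X)$ be the spectral subspace of $-\Delta$ for the interval $[\lambda^2-\lambda^{-1},\lambda^2+\lambda^{-1}]$.

**Theorem 2.2** (Narrow windows on the universal cover). *There is $\kappa\in(0,1/2]$, depending only on $M$, such that for all $1\le\mu\le\lambda$ and all unit vectors $u\in\mathcal E_\lambda$, $v\in\mathcal E_\mu$,*
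$$\big|\lambda^{-m}\langle Du,v\rangle-\langle D\rangle\langle u,v\rangle\big|\lesssim\lambda^{-\kappa}.\tag{2.1}$$
*For $m=0$, the constant is uniform over functions of $C^2$ norm at most one.*

Now let $M$ be an orientable surface. A uniformly random $\phi_n\in\operatorname{Hom}(\Gamma,S_n)$ defines the *random cover* $M_n=\Gamma\backslash(X\times\{1,\dots,n\})$. An eigenfunction on $M_n$ is *new* if it is orthogonal to all functions lifted from $M$. Its *frequency* is the number $\lambda\ge0$ in (1.1). The following is our main theorem.

**Theorem 2.3** (QUE and mixing on random covers). *Let $M$ be a closed orientable surface of negative curvature. There is $\theta>0$, depending only on the genus, such that for each $D$ the following holds with probability $1-O(n^{-1/2})$. All normalized new eigenfunctions $\psi,\psi'$ on $M_n$ whose frequencies satisfy $\lambda'\le\lambda$ and $1\le\lambda\le n^\theta$ obey*
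$$\big|\lambda^{-m}\langle D\psi,\psi'\rangle-\langle D\rangle\langle\psi,\psi'\rangle\big|\lesssim\lambda^{-\kappa}.\tag{2.2}$$

The case $\psi=\psi'$ is QUE. The case $\psi\perp\psi'$ is the off-diagonal decay of quantum mixing [34], here for every pair and not only on average. In position space the estimate is uniform in the observable.

**Corollary 2.4** (Uniform equidistribution of mass). *With probability $1-O(n^{-1/2})$, every normalized new eigenfunction of frequency $1\le\lambda\le n^\theta$ satisfies*
$$\sup_{\operatorname{Lip}(a)\le1}\big|\langle a\psi,\psi\rangle-\langle a\rangle\big|\lesssim\lambda^{-\kappa/9},$$
*where the supremum runs over functions $a$ on $M$.*

Finally, we state a version for all dimensions. Let $\mathrm{reg}$ be the regular representation of $\Gamma$. We call a sequence of finite-dimensional unitary representations $\pi_n$ *strongly convergent* if
$$\limsup_{n\to\infty}\|\pi_n(x)\|\le\|\mathrm{reg}(x)\|\qquad\text{for all }r\ge1,\ x\in \mathbb C^{r\times r}\otimes\mathbb C[\Gamma].\tag{2.3}$$
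It suffices to know this for $r=1$, since $*$-homomorphisms of $C^*$-algebras are completely contractive. Sections of the flat bundle of a representation $\pi$ are vector-valued functions on $X$ with $\psi(\gamma x)=\pi(\gamma)\psi(x)$.

**Theorem 2.5** (Flat bundles). *Let $d\ge2$ and let $(\pi_n)$ be strongly convergent. For each $D$ there is a sequence $\Lambda_n\to\infty$ such that (2.2) holds for all normalized eigensections of the bundle of $\pi_n$ with $\lambda'\le\lambda$ and $1\le\lambda\le\Lambda_n$.*

Theorem 2.2 is proved in Section 5, and the other three statements in Section 6.

### 2.1. Examples

**Three-manifolds.** The fundamental group of every closed hyperbolic three-manifold has a strongly convergent sequence of unitary representations [23]. Theorem 2.5 applies to any negatively curved metric on such a manifold.

**Bounded frequencies.** In variable curvature, the right-hand side of (2.2) cannot be replaced by a quantity that vanishes as $n\to\infty$ at all bounded frequencies. To see this, let $M$ be a surface with nonconstant curvature $K$, and put $a=K-\langle K\rangle$. The heat kernel of $X$ satisfies
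$$p_t(x,x)=(4\pi t)^{-1}\big(1+tK(x)/3+O(t^2)\big).$$
Hence $I:=\int_M a(x)p_t(x,x)\,dx>0$ for some small $t$.

For $\gamma\ne1$, the expected number of fixed points of $\phi_n(\gamma)$ is bounded [21]. Summing the heat kernel over $\Gamma$ therefore gives
$$\frac1{n-1}\sum_{\psi_j\text{ new}}e^{-t\lambda_j^2}\langle a\psi_j,\psi_j\rangle\to I\quad\text{in probability}.$$
Moreover, $(n-1)^{-1}\sum_j e^{-t\lambda_j^2/2}\le\operatorname{Tr}e^{t\Delta_M/2}$. It follows that there are fixed $\Lambda,\delta>0$ such that, with probability tending to one, some new eigenfunction of frequency at most $\Lambda$ has $\langle a\psi,\psi\rangle\ge\delta$, although $\langle a\rangle=0$.

### 2.2. Main ideas of the proofs

**One family of horospheres.** We fix a Busemann function $b$ on $X$ and put $N=\nabla b$. The commutator of $\Delta$ with $N$ controls derivatives tangent to the level sets of $b$. The variation of the curvature only contributes a bounded error. Consequently $u\in\mathcal E_\lambda$ oscillates only in the directions $\pm N$, and each observable reduces to the function $\sigma_D\circ N$.

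**Transport and mixing.** The product $u\bar v$ splits into two densities, each transported by $N$ up to a phase and an error $O(\lambda^{-1})$. We may thus replace $\sigma_D$ by $\sigma_D\circ g_t$ for $t=c\log\lambda$. After subtracting the mean, this function has small averages on pieces of horospheres, whereas the densities are regular along them.

**Passage to covers.** A narrow spectral projection has long range, while the quantitative form of strong convergence concerns operators of bounded range. We therefore encode (2.1) in the norm of an operator of range two. It is a small perturbation of a spectral multiplier that peaks at the frequencies of interest.

## 3. Regularity along horospheres

We write $C_b^\infty$ for functions and tensors on $X$ with all covariant derivatives bounded. Objects on $M$ and $SM$ are identified with their lifts. Since $X$ covers a closed manifold, $C_c^\infty$ is dense in each Sobolev space $H^j(X)$, and
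$$\|u\|_{H^j}\lesssim\|(1-\Delta)^{j/2}u\|.\tag{3.1}$$
This also holds for flat unitary bundles over $M$, with constants independent of the bundle. In particular, unit vectors $u\in\mathcal E_\lambda$ satisfy
$$\|u\|_{H^j}\lesssim\lambda^j,\qquad\|(\Delta+\lambda^2)u\|_{H^j}\lesssim\lambda^{j-1}.\tag{3.2}$$
These bounds justify all integrations by parts below.

Fix a geodesic ray $\ell$ in $X$ and set
$$b(x)=\lim_{t\to\infty}\big(\operatorname{dist}(x,\ell(t))-t\big),\qquad N=\nabla b,\qquad H=\operatorname{div}N .$$
The field $N$ has unit length and its integral curves are geodesics. A vector field $Y$ is *tangential* if $Yb=0$. With $\nabla^\perp u=\nabla u-(Nu)N$, we have
$$\Delta u=N^2u+HNu+\operatorname{div}\nabla^\perp u.\tag{3.3}$$

We use two standard facts. First, if the curvature lies in $[-k_2^2,-k_1^2]$ with $0<k_1\le k_2$, then [10]
$$k_1|\nabla^\perp u|^2\le\operatorname{Hess}b\,(\nabla u,\nabla\bar u)\le k_2|\nabla^\perp u|^2.\tag{3.4}$$
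Second, $N\in C_b^\infty$. Indeed, the graph of $N$ is a weak unstable leaf of the geodesic flow, and its restrictions to the horospheres $\{b=s\}$ are strong unstable leaves. By the unstable manifold theorem [15], the local leaves in $SM$ form a bounded family of $C^\infty$ discs. By (3.4), they are uniformly transverse to the fibres of $SM$.

**Proposition 3.1** (Tangential derivatives). *For all $\lambda\ge1$ and $u\in\mathcal E_\lambda$,*
$$\|\nabla^\perp u\|\lesssim\|u\|.\tag{3.5}$$

*Proof.* Let $\|u\|=1$. Integration by parts gives
$$\operatorname{Re}\langle-\Delta u,Nu\rangle=\int\operatorname{Hess}b\,(\nabla u,\nabla\bar u)-\frac12\int H|\nabla u|^2,$$
$$\operatorname{Re}\langle-\Delta u,\tfrac12Hu\rangle=\frac12\int H|\nabla u|^2-\frac14\int(\Delta H)|u|^2 .$$
The operator $N+H/2$ is antisymmetric, so $\operatorname{Re}\langle u,(N+H/2)u\rangle=0$. Adding the two identities, we obtain
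$$\int\operatorname{Hess}b\,(\nabla u,\nabla\bar u)=\frac14\int(\Delta H)|u|^2-\operatorname{Re}\big\langle(\Delta+\lambda^2)u,(N+H/2)u\big\rangle .$$
The first term on the right is $O(1)$. The second is $O(\lambda^{-1}\cdot\lambda)$ by (3.2). Now (3.4) gives the claim. ∎

## 4. The transport equation

Throughout this section, $1\le\mu\le\lambda$, and $u\in\mathcal E_\lambda$, $v\in\mathcal E_\mu$ are unit vectors. Thus $\|v\|_{H^j}\lesssim\lambda^j$, and (3.5) holds for both $u$ and $v$. We define
$$w_0=u,\qquad w_1=-i\lambda^{-1}Nu,\qquad\rho_j=w_j\bar v,\qquad\rho_\pm=\rho_0\pm\rho_1 .$$
Then $\|w_j\|\lesssim1$ and $\|\rho_j\|_{L^1}\lesssim1$. The two densities $\rho_0,\rho_1$ describe all observables.

**Lemma 4.1** (Reduction to densities). *Write $m=2l+j$ with $j\in\{0,1\}$. Then*
$$\lambda^{-m}\langle Du,v\rangle=\int_X(\sigma_D\circ N)\,\rho_j+O(\lambda^{-1}).$$
*For $m=0$ there is no error term.*

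*Proof.* Let $m\ge1$. Call an operator *negligible* if it is a finite sum $D_0+\sum_kD_kY_k$, where the $Y_k$ are tangential, $D_0$ and the $D_k$ have order at most $m-1$, and all coefficients are in $C_b^\infty$. Since $\langle D_kY_ku,v\rangle=\langle Y_ku,D_k^*v\rangle$, its matrix element is $O(\lambda^{m-1})$ by (3.2) and (3.5).

The operator $D$ is a finite sum of products of a function and at most $m$ vector fields on $M$. On $X$, split each field as $V=\langle V,N\rangle N+Y$ with $Y$ tangential, and commute the tangential factors to the right. Modulo negligible operators, this gives
$$D\equiv(\sigma_D\circ N)(-iN)^m .$$
Applying the same argument to $(-\Delta)^l$, we get $D\equiv(\sigma_D\circ N)(-iN)^j(-\Delta)^l$. By (3.2), replacing $(-\Delta)^lu$ with $\lambda^{2l}u$ costs $O(\lambda^{m-3})$. ∎

**Proposition 4.2** (Regularity and transport). *Let $\tau=(\lambda^2-\mu^2)/(2\lambda)$. For all tangential fields $Y\in C_b^\infty$ and all functions $f\in C_b^\infty$,*
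$$\Big|\int\rho_\pm\operatorname{div}Y\Big|\lesssim\|Y\|_\infty+\lambda^{-1}\|Y\|_{C^1},\tag{4.1}$$
$$\Big|\int\rho_\pm\,(Nf\pm i\tau f)\Big|\lesssim\lambda^{-1}\|f\|_{C^2}.\tag{4.2}$$

*Proof.* We begin with (4.1). By (3.5),
$$\int\rho_0\operatorname{div}Y=-\int\big((Yu)\bar v+uY\bar v\big)=O(\|Y\|_\infty).$$
For $\rho_1$, we use $YN=NY+[Y,N]$ and integrate by parts twice:
$$\int(Nu)\bar v\operatorname{div}Y=-\int(Nu)Y\bar v+\int(Yu)(N+H)\bar v-\int([Y,N]u)\,\bar v .$$
The first two terms are $O(\lambda\|Y\|_\infty)$. The field $[Y,N]$ is tangential, because $Nb=1$ and $Yb=0$. So the last term is $O(\|Y\|_{C^1})$. Division by $\lambda$ proves (4.1).

For (4.2), assume $\|f\|_{C^2}\le1$. Moving the Laplacian onto $v$ gives
$$\big\langle(\Delta+\lambda^2)(fw_j),v\big\rangle=2\lambda\tau\int f\rho_j+O(1).\tag{4.3}$$
On the other hand, with $Y=\nabla^\perp f$,
$$(\Delta+\lambda^2)(fw_j)=2(Nf)(Nw_j)+2Yw_j+(\Delta f)w_j+f(\Delta+\lambda^2)w_j.\tag{4.4}$$

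We claim that each of the last three terms contributes $O(1)$ when paired with $v$. For $Yw_j$, move $Y$ onto $\bar v$ and use (3.5). For $(\Delta f)w_j$ the claim is immediate, and for $f(\Delta+\lambda^2)w_0$ it follows from (3.2).

To treat $f(\Delta+\lambda^2)w_1$, note that the second order part of $[\Delta,N]u$ is $2\langle\operatorname{Hess}b,\operatorname{Hess}u\rangle$, and that $\operatorname{Hess}b$ annihilates $N$. Hence
$$[\Delta,N]u=2\operatorname{div}\big(\operatorname{Hess}b\cdot\nabla^\perp u\big)+Zu$$
for a bounded vector field $Z$. One integration by parts yields $\langle f[\Delta,N]u,v\rangle=O(\lambda)$. Also $\|N(\Delta+\lambda^2)u\|\lesssim1$. Since $w_1$ carries the factor $\lambda^{-1}$, the claim follows.

It remains to evaluate the first term of (4.4). By definition and by (3.3),
$$Nw_0=i\lambda w_1,\qquad Nw_1=i\lambda w_0-i\lambda^{-1}\big[(\Delta+\lambda^2)u-HNu-\operatorname{div}\nabla^\perp u\big].$$
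The integral of the bracket against $(Nf)\bar v$ is $O(\lambda)$, where we integrate the divergence by parts. Comparing (4.3) with (4.4), we conclude that
$$2i\lambda\int(Nf)\rho_{1-j}=2\lambda\tau\int f\rho_j+O(1),\qquad j=0,1.$$
The sum and the difference of these two relations give (4.2). ∎

## 5. Equidistribution – Proof of Theorem 2.2

The next proposition concerns only the geodesic flow.

**Proposition 5.1** (Regular, almost invariant densities). *There is $\kappa\in(0,1/2]$, depending only on $M$, with the following property. Let $\delta\in(0,1]$, $\tau\in\mathbb R$ and $\|\rho\|_{L^1(X)}\le1$. Suppose that*
$$\Big|\int\rho\operatorname{div}Y\Big|\le\|Y\|_\infty+\delta\|Y\|_{C^1},\qquad\Big|\int\rho\,(Nf+i\tau f)\Big|\le\delta\|f\|_{C^2}\tag{5.1}$$
*for all tangential $Y\in C_b^\infty$ and all $f\in C_b^\infty$. Then every $a\in C^\infty(SM)$ with $\int a\,dL=0$ satisfies*
$$\Big|\int_X\rho\cdot(a\circ N)\Big|\lesssim\delta^\kappa\|a\|_{C^2}.$$

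*Proof of Theorem 2.2.* By Proposition 4.2, a fixed multiple of $\rho_\pm$ satisfies the hypotheses of Proposition 5.1, with $\delta=\lambda^{-1}$ and $\pm\tau$ in place of $\tau$. We apply it to $a=\sigma_D-\langle D\rangle$. Since $\rho_0$ and $\rho_1$ are combinations of $\rho_\pm$, Lemma 4.1 gives
$$\lambda^{-m}\langle Du,v\rangle=\langle D\rangle\int\rho_j+O(\lambda^{-\kappa}).$$
If $m$ is even, then $\int\rho_j=\langle u,v\rangle$. If $m$ is odd, then $\sigma_D$ is odd on each fibre and $\langle D\rangle=0$. For $m=0$, only the $C^2$ norm of the observable was used. ∎

To prove Proposition 5.1, we choose charts adapted to the horospheres. Since $|N|=1$ and $N\in C_b^\infty$, there are a small ball $B\subset\mathbb R^{d-1}$, a small interval $I$, both centred at zero, and charts $\Psi_k:B\times I\to X$ with the following properties:

- $b(\Psi_k(y,s))-s$ is constant for each $k$;
- the derivatives of $\Psi_k$ and $\Psi_k^{-1}$ are bounded uniformly in $k$;
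- the images have bounded overlap, and there is a partition of unity $(\vartheta_k)$ with uniformly bounded derivatives and $\operatorname{supp}\vartheta_k\subset\Psi_k(\frac12B\times\frac12I)$.

The following consequence of exponential mixing is proved in Appendix A.

**Lemma 5.2** (Expanding horospheres). *Let $a\in C^1(SM)$ have mean zero and let $\varphi\in C^1_c(\frac12B)$. Uniformly in $k$, $s\in\frac12I$ and $t\ge0$,*
$$\Big|\int\varphi(y)\,a\big(g_tN(\Psi_k(y,s))\big)\,dy\Big|\lesssim e^{-ct}\|\varphi\|_{C^1}\|a\|_{C^1}.$$

*Proof of Proposition 5.1.* Assume $\|a\|_{C^2}\le1$ and put $f_t=a\circ g_t\circ N$. There is $\omega>0$, depending only on $M$, such that $\|f_t\|_{C^2}\lesssim e^{\omega t}$ for $t\ge0$. The integral curves of $N$ are geodesics, so $\partial_tf_t=Nf_t$. The second bound in (5.1) therefore controls the derivative of $e^{i\tau t}\int\rho f_t$, and
$$\Big|\int\rho f_0\Big|\le\Big|\int\rho f_t\Big|+C\delta e^{\omega t}.\tag{5.2}$$

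We now write $f_t$ as the divergence of a small tangential field plus a small function. Let $J_k$ be the volume density in the chart $\Psi_k$, and set $G_k=\vartheta_kJ_kf_t$ in that chart. Let $\varphi_\varepsilon$ be a standard mollifier on $\mathbb R^{d-1}$, with $\varepsilon$ less than a quarter of the radius of $B$. Denote by $G_k^\varepsilon$ the convolution of $G_k$ with $\varphi_\varepsilon$ in the variable $y$. Then
$$G_k-G_k^\varepsilon=\operatorname{div}_yZ_k,\qquad Z_k(y,s)=\int\varphi_\varepsilon(h)\,h\int_0^1G_k(y-rh,s)\,dr\,dh .$$
The field $Y_k=J_k^{-1}Z_k\cdot\partial_y$ is tangential and compactly supported in the chart. Its Riemannian divergence is $J_k^{-1}\operatorname{div}_yZ_k$. Summing over $k$, we obtain
$$f_t=\operatorname{div}Y+f',\qquad Y=\sum_kY_k,\qquad f'=\sum_kJ_k^{-1}G_k^\varepsilon .$$

By bounded overlap, $\|Y\|_\infty\lesssim\varepsilon$ and $\|Y\|_{C^1}\lesssim e^{\omega t}$. Each value of $G_k^\varepsilon$ is an integral of the form in Lemma 5.2, with a weight of $C^1$ norm $O(\varepsilon^{-d})$. Hence $\|f'\|_\infty\lesssim\varepsilon^{-d}e^{-ct}$. The first bound in (5.1) and (5.2) now give
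$$\Big|\int\rho f_0\Big|\lesssim\varepsilon+\varepsilon^{-d}e^{-ct}+\delta e^{\omega t}.$$
Choose $e^{\omega t}=\delta^{-1/2}$, and let $\varepsilon$ be a small fixed multiple of $e^{-ct/(d+1)}$. This proves the proposition with $\kappa=\min\{1/2,\ c/(2\omega(d+1))\}$. ∎

## 6. Passage to covers and flat bundles

Fix a sufficiently large absolute integer $\lambda_0\ge4$. We call $(\lambda,\mu)$ *admissible* if $\lambda\ge\lambda_0$ and $\lambda/4\le\mu\le\lambda$. Near an admissible pair, the estimate (2.2) follows from a single norm inequality.

**Proposition 6.1** (A test element in the group algebra). *There is a finite set $S\subset\Gamma$, depending only on $M$, with the following property. For each $D$ and each admissible $(\lambda,\mu)$, there is a nonzero self-adjoint $x\in\mathbb C^{r\times r}\otimes\mathbb C[\Gamma]$, supported in $S$ and with $r\lesssim\lambda^{2d+12}$, for which the following implication holds. If a finite-dimensional unitary representation $\pi$ satisfies*
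$$\|\pi(x)\|\le(1+\lambda^{-6})\|\mathrm{reg}(x)\|,\tag{6.1}$$
*and $\psi,\psi'$ are normalized eigensections with frequencies within $\lambda^{-3}$ of $\lambda$ and $\mu$ respectively, then*
$$\big|\lambda^{-m}\langle D\psi,\psi'\rangle-\langle D\rangle\langle\psi,\psi'\rangle\big|\lesssim\lambda^{-\kappa}.$$
*For $m=0$, the constants are uniform over functions of $C^2$ norm at most one.*

*Proof.* *Step 1: An operator of bounded range.* Let $\chi$ be the Fourier transform of a smooth even probability density supported in $[-1,1]$. It is a real, even Schwartz function with
$$1-Cs^2\le\chi(s),\qquad|\chi(s)|\le1-c\min\{s^2,1\}.$$
For $\nu\in\{\lambda,\mu\}$, put $h_\nu(s)=\chi(s-\nu)+\chi(s+\nu)$. For $s\ge0$, the second term is $O(\lambda^{-6})$. Also, $|s^2-\nu^2|>\nu^{-1}$ implies $|s-\nu|\ge\nu^{-2}/3$. If $\lambda_0$ is large, it follows that for $s\ge0$,
$$\begin{aligned}
h_\nu(s)^2&\le1+C\lambda^{-6}&&\text{always},\\
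h_\nu(s)^2&\le1-c\lambda^{-4}&&\text{if }|s^2-\nu^2|>\nu^{-1},\\
h_\nu(s)&=1+O(\lambda^{-6})&&\text{if }|s-\nu|\le\lambda^{-3}.
\end{aligned}\tag{6.2}$$

Set $Q_\nu=h_\nu(\sqrt{-\Delta})$, $A=\lambda^{-m}D-\langle D\rangle$ and $R=Q_\mu AQ_\lambda$. By (3.1), $\|AQ_\lambda\|+\|A^*Q_\mu\|\lesssim1$. On $L^2(X)\oplus L^2(X)$ we consider the self-adjoint operator
$$T=\begin{pmatrix}Q_\lambda^2&\lambda^{-5}R^*\\ \lambda^{-5}R&Q_\mu^2\end{pmatrix}.$$
Let $T_\pi$ be the operator given by the same formula on the flat bundle of $\pi$.

*Step 2: The norm on the universal cover.* Split a unit vector $z=(u,v)$ orthogonally as $z_0+z_1$, with $z_0\in\mathcal E_\lambda\oplus\mathcal E_\mu$. Each $Q_\nu$ preserves $\mathcal E_\nu$. Theorem 2.2 and $\|R\|\lesssim1$ therefore give
$$|\langle Ru,v\rangle|\lesssim\lambda^{-\kappa}+\|z_1\| .$$
Together with (6.2), this yields
$$|\langle Tz,z\rangle|\le1+C\lambda^{-6}-c\lambda^{-4}\|z_1\|^2+C\lambda^{-5}\big(\lambda^{-\kappa}+\|z_1\|\big).$$
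The two terms containing $z_1$ add up to at most $C\lambda^{-6}$. Hence
$$\|T\|\le1+C\lambda^{-5-\kappa}.\tag{6.3}$$

*Step 3: Finite rank approximation.* Each $Q_\nu$ is a superposition of the operators $\cos(t\sqrt{-\Delta})$ with $|t|\le1$. By finite propagation speed, $T$ has a $\Gamma$-invariant kernel $k(p,q)$ supported in $\operatorname{dist}(p,q)\le2$, and $T_\pi$ acts on equivariant functions through the same kernel.

Fix a bounded fundamental domain $\mathcal F$. Let $x_\gamma$ be the operator on $L^2(\mathcal F;\mathbb C^2)$ with kernel $k(p,\gamma q)$. Then $x_\gamma^*=x_{\gamma^{-1}}$, and $x_\gamma=0$ outside a finite set $S$ depending only on $M$. Moreover,
$$T_\pi=\sum_{\gamma\in S}x_\gamma\otimes\pi(\gamma),\qquad T\cong\sum_{\gamma\in S}x_\gamma\otimes\mathrm{reg}(\gamma).$$

By (3.1) and the Sobolev inequality, $\|Q_\nu\|_{L^2\to L^\infty}\lesssim\lambda^d$. Each entry of $T$ is some $Q_\nu$ times an operator of norm $O(1)$. Thus each $x_\gamma$ has Hilbert–Schmidt norm $O(\lambda^d)$.

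Let $P$ be the orthogonal projection onto the span of all left and right singular vectors of all $x_\gamma$ with singular value above $\lambda^{-6}$. Its rank satisfies $r\lesssim\lambda^{2d+12}$, and $\|x_\gamma-Px_\gamma P\|\le2\lambda^{-6}$. We define
$$x=\sum_{\gamma\in S}Px_\gamma P\otimes\gamma .$$
Then $\|\mathrm{reg}(x)\|\le\|T\|$, so (6.1) and (6.3) imply
$$\|T_\pi\|\le\|\pi(x)\|+C\lambda^{-6}\le1+C\lambda^{-5-\kappa}.\tag{6.4}$$
Should $x$ vanish, the bound on $\|T_\pi\|$ holds for every $\pi$, and we replace $x$ by $1$.

*Step 4: Testing on eigensections.* Take $z=2^{-1/2}(\psi,\zeta\psi')$, where $|\zeta|=1$ is chosen so that $\langle A\psi,\zeta\psi'\rangle\ge0$. The last line of (6.2) gives
$$\langle T_\pi z,z\rangle\ge1-C\lambda^{-6}+\tfrac12\lambda^{-5}|\langle A\psi,\psi'\rangle| .$$
Comparison with (6.4) proves the proposition. ∎

**Lemma 6.2** (Discretization of the frequencies). *For each $\Lambda\ge1$ there is a set of $O(\Lambda^8)$ admissible pairs with $\lambda\le\Lambda$ and the following property. If $\pi$ satisfies (6.1) for each of these pairs, then (2.2) holds for all its normalized eigensections with frequencies $\lambda'\le\lambda$, $1\le\lambda\le\Lambda$.*

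*Proof.* Denote the two frequencies by $s'\le s$. If $1\le s\le\lambda_0$, then (2.2) follows from (3.1). If $s'<s/2$, then $\langle\psi,\psi'\rangle=0$ and
$$(s^2-s'^2)\langle D\psi,\psi'\rangle=\langle[\Delta,D]\psi,\psi'\rangle=O(s^{m+1}),$$
which again gives (2.2).

In the remaining case, let $k=\lfloor s\rfloor$ and round $s$ and $s'$ down to multiples $\lambda$ and $\mu$ of $(k+1)^{-3}$. The pair $(\lambda,\mu)$ is admissible, and both rounding errors are at most $\lambda^{-3}$. For each $k$, only $O(k^7)$ pairs arise. Proposition 6.1 applies, and replacing $\lambda^{-m}$ by $s^{-m}$ costs $O(s^{-4})$. ∎

*Proof of Theorem 2.5.* For fixed $\Lambda$, Lemma 6.2 requires finitely many inequalities (6.1). By (2.3), they all hold for large $n$. The constant in (2.2) does not depend on $\Lambda$, so we may let $\Lambda=\Lambda_n$ tend to infinity sufficiently slowly. ∎

For a random cover of a surface, let $\pi_n$ be the permutation representation of $\phi_n$, restricted to vectors with coordinate sum zero. Its eigensections are exactly the new eigenfunctions of $M_n$. The probabilistic input is the following theorem.

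**Theorem 6.3** (Magee, Puder and van Handel [22, Theorem 6.1]; see also [11, Section 2.3]). *Let $\Gamma$ be the fundamental group of a closed orientable surface of genus at least two. For every nonzero self-adjoint $x\in\mathbb C^{r\times r}\otimes\mathbb C[\Gamma]$, $n\ge1$ and $\varepsilon\in(0,1]$,*
$$\mathbb P\big(\|\pi_n(x)\|\ge(1+\varepsilon)\|\mathrm{reg}(x)\|\big)\le\frac{C_0\,r}{n\,\varepsilon^{\beta}}.$$
*Here $\beta>0$ depends only on the genus, and $C_0$ only on the genus and the maximal word length in the support of $x$.*

*Proof of Theorem 2.3.* Put $\theta=1/(50+12\beta)$ and $\Lambda=n^\theta$. The test elements of Proposition 6.1 are supported in the fixed set $S$, and for $d=2$ they have size $r\lesssim\Lambda^{16}$. By Theorem 6.3, each inequality (6.1) fails with probability $O(\Lambda^{16+6\beta}/n)$. Lemma 6.2 requires $O(\Lambda^8)$ of them. The total probability of failure is
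$$O(\Lambda^{24+6\beta}/n)=O(\Lambda^{-1}n^{-1/2}).\tag{6.5}$$
This proves the theorem. ∎

*Proof of Corollary 2.4.* Let $(e_j)$ be an orthonormal eigenbasis of $M$, with frequencies $s_j$. The Sobolev inequality gives $\|e_j\|_\infty\lesssim(1+s_j)^2$ and $\|e_j\|_{C^2}\lesssim(1+s_j)^4$. By Weyl's law, $O(\Lambda)$ indices satisfy $s_j\le\Lambda^{1/2}$.

Apply the preceding proof to $e_j/\|e_j\|_{C^2}$ for each such index. The constants are uniform. By (6.5), with probability $1-O(n^{-1/2})$ we have
$$|\langle e_j\psi,\psi\rangle-\langle e_j\rangle|\lesssim(1+s_j)^4\lambda^{-\kappa}\tag{6.6}$$
for all these $j$ and all $\psi$ in the statement. If $s_j>\Lambda^{1/2}\ge\lambda^{1/2}$, then (6.6) follows from the bound on $\|e_j\|_\infty$.

Let $a$ be $1$-Lipschitz, and assume without loss of generality that it has mean zero. Mollification at scale $\eta$ gives $a_\eta$ with $\|a-a_\eta\|_\infty\lesssim\eta$ and
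$$|\langle a_\eta,e_j\rangle|\lesssim\eta^{-8}(1+s_j)^{-8}.$$
Since $\sum_j(1+s_j)^{-4}<\infty$, summing (6.6) yields
$$|\langle a\psi,\psi\rangle|\lesssim\eta+\eta^{-8}\lambda^{-\kappa}.$$
The choice $\eta=\lambda^{-\kappa/9}$ finishes the proof. ∎

## Appendix A. Equidistribution of expanding horospheres

We prove Lemma 5.2 by the thickening argument of Margulis [24]. It rests on two known properties of the geodesic flow of $M$.

**Exponential mixing** ([20]; for surfaces, [8]). If $\Phi,a\in C^1(SM)$ and $\int a\,dL=0$, then for $t\ge0$,
$$\Big|\int\Phi\cdot(a\circ g_t)\,dL\Big|\lesssim e^{-c_0t}\|\Phi\|_{C^1}\|a\|_{C^1},\tag{A.1}$$
where $c_0>0$ depends only on $M$.

**Absolute continuity of the weak stable foliation** ([4]; see also [32]). Consider two small $(d-1)$-dimensional discs in $SM$ with bounded $C^2$ parametrizations, uniformly transverse to the weak stable leaves. Suppose that the parametrizations are $\eta$-close in $C^1$, with $\eta$ small. Then the holonomy between the discs moves points a distance $O(\eta)$ along the leaves. It is absolutely continuous with Jacobian $1+O(\eta^\alpha)$, where $\alpha\in(0,1]$ depends only on $M$.

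*Proof of Lemma 5.2.* Normalize $\|\varphi\|_{C^1}=\|a\|_{C^1}=1$. The map $y\mapsto N(\Psi_k(y,s))$, projected to $SM$, parametrizes a strong unstable disc. Extend it to a chart $\iota(y,z)$ of $SM$, with $z$ in a small ball of $\mathbb R^d$, so that the disc is $\{z=0\}$. The size of the ball and the $C^3$ bounds on $\iota$ and its inverse can be chosen independently of $k$ and $s$. Set
$$I_t(z)=\int\varphi(y)\,a(g_t\iota(y,z))\,dy .$$

For small $z$, let $h_z$ be the weak stable holonomy from $\iota(\cdot,0)$ to $\iota(\cdot,z)$, written in the coordinate $y$. It is defined on $\frac34B$ and its image contains $\frac12B$. Furthermore, $|h_z(y)-y|\lesssim|z|$, and its Jacobian is $1+O(|z|^\alpha)$.

For $t\ge0$, the flow increases distances within weak stable leaves by at most a constant factor. The substitution $y\mapsto h_z(y)$ therefore gives
$$|I_t(z)-I_t(0)|\lesssim|z|^\alpha$$
uniformly in $t\ge0$.

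Now average $I_t(z)$ against a standard mollifier supported in $|z|\le\eta$. The average equals $\int\Phi\cdot(a\circ g_t)\,dL$ for a function $\Phi$ with $\|\Phi\|_{C^1}\lesssim\eta^{-d-1}$. By (A.1),
$$|I_t(0)|\lesssim\eta^\alpha+\eta^{-d-1}e^{-c_0t}.$$
Taking $\eta$ to be a small fixed multiple of $e^{-c_0t/(d+2)}$ proves the lemma. ∎
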